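\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\E}{\mathrm{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|_n}

\title{Asymptotic Equivalence and Exactly Optimal\\ Adaptive Inference in Nonparametric IV Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the nonparametric instrumental variables (NPIV) model, with an unknown conditional expectation operator and an unknown heteroskedastic error distribution, is asymptotically equivalent to a Gaussian inverse problem with a known operator, up to a vanishing fraction of the sample. A data-driven transformation turns the sample into a linear map $\widehat A$ and a vector whose law is close to $\mathcal N(\widehat Ah,I)$ in total variation, uniformly over all strengths of the instruments. The transformation loses no information under a condition that involves only the number of instruments needed and a modulus of continuity. Under the usual link and sieve assumptions, this condition holds for every smoothness $p>d_x/2$. For $p<d_x/2$, no such transformation exists in mildly ill-posed models. As a consequence, every null hypothesis has a feasible test that controls size uniformly and matches, constants included, the best test that knows the operator. The same holds for estimators and confidence sets. We find the exact minimax power for a simple null, and show that monotonicity can be tested only at the rate of estimation, up to logarithms.
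\end{abstract}

\section{Introduction}

This paper determines how much a random sample reveals about the structural function $h$ in the nonparametric instrumental variables (NPIV) model
\begin{equation}\label{model}
Y=h(X)+U,\qquad \E[U|W]=0 .
\end{equation}
The regressors $X\in\mathbb R^{d_x}$ may be endogenous, and $W\in\mathbb R^{d_w}$ collects the instruments. Neither the operator $Th(w)=\E[h(X)|W=w]$ nor the distribution of $U$ is known. We show that, for inference on $h$, a sample of size $n$ is asymptotically worth the same as one observation of
\begin{equation}\label{gauss}
\sqrt n\,\sigma^{-1}Th+\xi ,
\end{equation}
where $\xi$ is Gaussian white noise on $L^2(W)$, and both $T$ and the conditional error variance $\sigma^2(\cdot)$ are \emph{known}.

Our starting point is Breunig and Chen (2024). They seek a data-driven test of an economic restriction on $h$ that controls size and has optimal power when smoothness and instrument strength are unknown. Their test attains the minimax $L^2$ rate for a simple null, up to an iterated logarithm. It requires a link condition between $T$ and a known basis, smoothness $p\ge 3d_x/4$ and, for composite nulls, a high-level condition on a restricted estimator. The general question remains: for a given restriction, how much power is available, and can all of it be obtained without knowing $T$? No single rate can be the answer, because monotonicity turns out to be polynomially harder to test than a simple null. We answer the question for all restrictions at once by identifying the limit experiment. There are three main results.

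First, we construct a randomized transformation of the sample into a linear map $\widehat A$ and a vector $Z$. Given $\widehat A$, the law of $Z$ is within $o(1)$ of $\mathcal N(\widehat Ah,I)$ in total variation. This holds uniformly over all distributions with a bounded conditional density and bounded conditional fourth moments. No identification condition is needed. Every test that is valid in the Gaussian model thus gives an asymptotically valid NPIV test.

Second, the transformation is fully efficient. Let $K_n$ be the number of sieve terms needed to approximate the optimal instruments. Let $\omega_n$ be the $L^2$ distance at which two structural functions become distinguishable in \eqref{gauss}. If
\begin{equation}\label{crit}
K_n^{1+\delta}\omega_n^2\to0\quad\text{for some }\delta>0,
\end{equation}
then $(\widehat A,Z)$ is as informative as \eqref{gauss} with sample size $n(1-o(1))$. Conversely, an NPIV sample of size $n$ can be generated from \eqref{gauss} with sample size $n(1+o(1))$. No link condition is involved.

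Third, the exponent in \eqref{crit} is sharp. Suppose that a link condition holds and that $J^\kappa$ instruments are needed for $J$ structural basis functions; Breunig and Chen have $\kappa=1$. Then \eqref{crit} holds if $p>\kappa d_x/2$. If $p<\kappa d_x/2$ and the model is mildly ill-posed, ignorance of $T$ can cost a positive power of the sample size, even when there are only two candidates for $h$.

It follows that every null hypothesis, convex or not, has a feasible test that performs as well as the best test based on knowledge of $T$ and $\sigma$. The comparison includes constants and covers alternatives separated in any norm. For a simple null we compute the limiting minimax power. For monotonicity we show that no test attains the rate for a simple null, so Theorem 4.2 of Breunig and Chen cannot apply to this restriction in mildly ill-posed models.

Existing optimality theory for the function $h$ concerns rates, one problem at a time. See Hall and Horowitz (2005) and Chen and Reiss (2011) for $L^2$ estimation, Chen and Christensen (2018) and Chen, Christensen, and Kankanala (2025) for the sup-norm, and Han, Lane, and Sokullu (2026) for weak instruments. For a finite-dimensional parameter, Chamberlain (1987) found the efficiency bound and Newey (1990) attained it with estimated instruments. Our theorem is the nonparametric counterpart of those two results. Andrews and Mikusheva (2022) derive a limit experiment for weakly identified GMM.

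Global asymptotic equivalence goes back to Brown and Low (1996) and Nussbaum (1996); see also Carter (2007), Reiss (2008), and Jirak, Meister, and Rohde (2026). The closest result is due to Meister (2011). He reduces functional linear regression with exogenous Gaussian errors and a known design distribution to a white noise inverse problem, and obtains the sharp constant for quadratic risk when the design distribution is unknown. We know of no earlier equivalence theorem for the NPIV model with an unknown operator.

Section~\ref{sec:preview} describes the transformation. Section~\ref{sec:equiv} states the equivalence theorems and shows that their threshold is sharp. Section~\ref{sec:inference} applies them to testing, estimation and confidence sets. Appendices~\ref{app:A} and~\ref{app:B} contain the proofs.

\paragraph{Basic Notation.}
We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_W$ for the norm of $L^2(W)$. For a matrix or operator, $\|\cdot\|$ is the operator norm, $\|\cdot\|_F$ the Frobenius (Hilbert--Schmidt) norm, and $\lambda_j(\cdot)$ the $j$th largest singular value. The positive part of a symmetric matrix $V$ is $V_+$. Total variation distance is denoted by $\TV$, and ``wpa1'' means with probability approaching one. We write $a_n\asymp b_n$ if $a_n/b_n$ is bounded away from zero and infinity.

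\section{Preview of the Gaussian Reduction}\label{sec:preview}

Section~\ref{sec:model} defines the two experiments to be compared. Section~\ref{sec:steps} gives the transformation.

\subsection{The NPIV Model and the Gaussian Model}\label{sec:model}

Fix a constant $C_0\ge4$ and a known probability measure $\mu$ on the range of $X$, such as Lebesgue measure on $[0,1]^{d_x}$. For functions of $x$, $\|\cdot\|$ is the norm of $L^2(\mu)$. Let $\{\psi_j\}$ be an orthonormal basis of $L^2(\mu)$ with $\sum_{j\le J}\psi_j(x)^2\le C_0J$ for all $x$ and $J$. Write $f_j$ for the coefficients of $f$, and $\Pi_J$ for the projection onto $\Psi_J=\operatorname{span}\{\psi_1,\dots,\psi_J\}$. With $s=p/d_x$, define
\[
\|f\|_s^2=\sum_{j\ge1}j^{2s}f_j^2,\qquad \mathbb H=\{f:\|f\|_s<\infty\},\qquad \mathcal H=\{h:\|h\|_s\le C_{\mathcal H}\}.
\]
Norms, adjoints and singular values of operators on $\mathbb H$ refer to $\|\cdot\|_s$. The index $p$ is only a lower bound on the smoothness of $h$. Smoother classes and shape restrictions are subsets of $\mathcal H$.

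Let $\mathcal K$ be an increasing sequence of integers whose consecutive ratios lie in $[2,C_0]$. For $K\in\mathcal K$, let $b^K(w)$ be a vector of $K$ instrument functions with $|b^K(w)|^2\le C_0K$. Their spans $\mathcal B_K$ are nested. Piecewise polynomials on dyadic cubes are an example.

\begin{assumption}\label{A1}
(i) Model \eqref{model} holds with $h\in\mathcal H$ and $\E[U^4|W]\le C_0$; (ii) the law of $X$ given $W$ has a $\mu$-density bounded by $C_0$; (iii) the eigenvalues of $\E[b^K(W)b^K(W)']$ lie in $[C_0^{-1},C_0]$ for all $K\in\mathcal K$.
\end{assumption}

Let $\mathcal P$ be the set of pairs $(\mathrm P,h)$ that satisfy Assumption~\ref{A1}, where $\mathrm P$ is the law of $(Y,X,W)$. We use pairs because $h$ need not be identified. In particular, $\mathcal P$ allows $X$ and $W$ to be independent.

A \emph{design} $\Lambda$ consists of a law of $(X,W)$ that satisfies Assumption~\ref{A1}(ii), (iii) and a positive function $\sigma(w)$ with $C_0^{-1}\le\sigma^2\le\sqrt{C_0}/2$. Let $\mathcal P(\Lambda)$ be the set of $(\mathrm P,h)\in\mathcal P$ that have this law of $(X,W)$ and satisfy $\E[U^2|W]\le\sigma^2(W)$. We call a procedure \emph{design-free} if it does not use knowledge of $\Lambda$.

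For a bounded linear map $A$ from $\mathbb H$ to a Hilbert space, let $\mathcal G(A)$ be the experiment in which $Ah$ is observed in standard Gaussian white noise, with $h\in\mathcal H$. Model \eqref{gauss} is $\mathcal G(S_n)$, where
\[
S_nf=\sqrt n\,\sigma^{-1}Tf\in L^2(W).
\]

\subsection{The Transformation}\label{sec:steps}

Let $s>1/2$ and $\epsilon\in(0,1/2]$. Put $\gamma=\frac14\min\{\epsilon,1-\frac1{2s}\}$ and $L=\lceil1/\gamma\rceil$. Split the sample into auxiliary blocks $0,1,\dots,2L+3$, each of size $m=\lfloor\epsilon n/(2L+4)\rfloor$, and a main block that contains the remaining $n_*\ge(1-\epsilon)n$ observations. Let $\mathbb E_i$ and $\mathbb E_*$ denote the averages over these blocks. For given $K$, write $b=b^K(W)$ and define $A_i:\mathbb H\to\mathbb R^K$ by
\[
A_if=\sqrt n\,\mathbb E_i[\,b\,f(X)].
\]

\paragraph{Step 1 (Number of instruments).}
Let $\mathcal K_n=\{K\in\mathcal K:K\ge\log\log n,\ K^{1+\epsilon}\le n^{2s/(2s+1)}\}$. Let $\widehat K$ be the largest $K\in\mathcal K_n$ such that
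\begin{equation}\label{select}
K^{1+\epsilon}\|f\|^2\le|A_0f|^2+\|f\|_s^2\quad\text{for all }f\in\mathbb H .
\end{equation}
If there is none, output $\widehat A=0$ and an independent $Z\sim\mathcal N(0,1)$. Otherwise continue with
\[
K=\widehat K,\qquad t=K^{1+\epsilon},\qquad J_0=\lceil t^{1/(2s+1)}\rceil,\qquad J=\min\bigl\{K,\,2\lceil n^{1/(2s+1)}K^{\epsilon/2}\rceil\bigr\}.
\]

\paragraph{Step 2 (Correction for the estimated operator).}
Let $B=(I+A_0^*A_0)^{-1}A_0^*$. Form the $K\times K$ matrices $H_i=(A_0-A_i)B$ and
\[
R_1=I+\sum_{l=1}^LH_1\cdots H_l,\qquad R_2=I+\sum_{l=1}^LH_{L+1}\cdots H_{L+l}.
\]

\paragraph{Step 3 (Pilot estimator and weights).}
Compute
\[
\widehat h=\Pi_{J_0}BR_1\sqrt n\,\mathbb E_{2L+1}[bY],\qquad \widehat U=Y-\widehat h(X),\qquad
\widehat\Omega=\mathbb E_{2L+2}\bigl[bb'\min(\widehat U^2,\log n)\bigr]+\epsilon I .
\]
Let the rows of the $J\times K$ matrix $Q$ be the $J$ leading left singular vectors of $\widehat\Omega^{-1/2}A_0$. Put $F=(1-\epsilon)Q\widehat\Omega^{-1/2}$.

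\paragraph{Step 4 (Output).}
Let $g=FR_2b$ and $\widehat V=(n/n_*)\,\mathbb E_{2L+3}[gg'\widehat U^2]$. Draw $\xi_0\sim\mathcal N(0,I_J)$ independently of the data, and output
\[
\widehat A=FA_0,\qquad Z=\widehat A\widehat h+\sqrt n\,\mathbb E_*[g\widehat U]+(I-\widehat V)_+^{1/2}\xi_0 .
\]

\begin{remark}[The role of Step 2]
Without $R_2$, estimating the operator leaves a bias in $Z$ of length about $\sqrt K\|\widehat h-h\|$, which need not vanish. The matrix $R_2$ replaces this bias by centered noise. Such noise is invisible in total variation under the much weaker condition $\sqrt K\|\widehat h-h\|^2\to0$, and \eqref{select} guarantees this when $s>1/2$. Products of independent factors that estimate a Neumann series appear in Agarwal, Bullins, and Hazan (2017) and are related to the higher-order corrections of Robins et al.\ (2008). Sample splitting for IV goes back to Angrist and Krueger (1995). Localization by a pilot estimator is standard in equivalence theory (Nussbaum, 1996).
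\end{remark}

\section{Asymptotic Equivalence}\label{sec:equiv}

Two features of a design matter. With $\tn f^2=\|S_nf\|_W^2+\|f\|_s^2$, let
\[
\omega_n=\sup_{f\ne0}\frac{\|f\|}{\tn f},\qquad
\rho_{n,K}=\sup_{f\ne0}\ \inf_{g\in\mathcal B_K}\frac{\|S_nf-\sigma g\|_W}{\tn f}.
\]
The first is a modulus of continuity of the inverse problem. The second measures how well the sieve approximates the optimal instruments $\sigma^{-2}Tf$.

\begin{definition}\label{def:reg}
A sequence of designs $\Lambda_n$ is \emph{regular} if there are $\delta>0$ and $K_n\in\mathcal K$ with $K_n\ge\log\log n$ such that $\rho_{n,K_n}\to0$ and $K_n^{1+\delta}\omega_n^2\to0$.
\end{definition}

Neither $\delta$ nor $K_n$ has to be known. Familiar sufficient conditions are a link condition with a positive nonincreasing sequence $\{\nu_j\}$,
\begin{equation}\label{link}
\|Tf\|_W^2\asymp\sum_{j\ge1}\nu_j^2f_j^2\quad\text{uniformly in }f,
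\end{equation}
and a sieve condition: for some $K(J)\in\mathcal K$ with $J\le K(J)=O(J^\kappa)$,
\begin{equation}\label{sieve}
\sup_{f\in\Psi_J,\,f\neq0}\dist(Tf,\mathcal B_{K(J)})/\|Tf\|_W\to0\quad\text{as }J\to\infty .
\end{equation}

\begin{proposition}\label{prop}
Let $\mathcal B_K$ consist of piecewise polynomials of a fixed degree on dyadic cubes of $[0,1]^{d_w}$, and let $\sigma$ be a fixed continuous function. Let \eqref{link} and \eqref{sieve} hold uniformly in $n$, where $\nu_j$ may depend on $n$. Suppose that $J_n=\max\{j:n\nu_j^2\ge j^{2s}\}$ is at least $\log\log n$. If $s>\kappa/2$, then the sequence of designs is regular.
\end{proposition}

For $\kappa=1$, conditions \eqref{link} and \eqref{sieve} correspond to Assumptions 1(iv) and 3 of Breunig and Chen (2024). The proposition covers mildly ill-posed models, $\nu_j=j^{-a}$, and severely ill-posed models, $\nu_j=\exp(-j^a/2)$; our $a$ is their $a/d_x$. It also covers weak instruments, where $\nu_j$ is multiplied by $n^{-c}$ for $j\ge2$ and some $c<1/2$. A bounded conditional density forces $a>1/2$ in the mildly ill-posed case.

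\subsection{The Lower Bound}

We first show that an NPIV sample contains no more information than \eqref{gauss}, even when the design is known.

\begin{theorem}\label{thm:lower}
Let $s>1/2$, let $\Lambda_n$ be regular, and let $0<c<c'$. There are Markov kernels, depending on $\Lambda_n$ but not on $h$, that map the observation in $\mathcal G(\sqrt{c'}S_n)$ to $\lfloor cn\rfloor$ triples $(Y_i,X_i,W_i)$ with the following property. Uniformly in $h\in\mathcal H$, the law of the triples is within $o(1)$ in total variation of a mixture of laws $\mathrm P^{\otimes\lfloor cn\rfloor}$ with $(\mathrm P,h)\in\mathcal P(\Lambda_n)$.
\end{theorem}

The proof refines the reduced-form argument of Chen and Reiss (2011). That argument adds the conditional variance of $h(X)$ to the error variance. We remove this excess, which matters for constants.

\subsection{The Upper Bound}

The next theorem is our main result.

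\begin{theorem}\label{thm:upper}
Let $s>1/2$. There is a sequence $\epsilon_n\to0$, depending only on $s$, $C_0$ and $C_{\mathcal H}$, such that the output $(\widehat A,Z)$ of Steps 1--4 with $\epsilon=\epsilon_n$ has the following properties.
\begin{enumerate}
\item[(i)] (Validity for all designs.) With $\mathcal L(Z|\widehat A)$ denoting the conditional law,
\[
\sup_{(\mathrm P,h)\in\mathcal P}\E\,\TV\bigl(\mathcal L(Z|\widehat A),\ \mathcal N(\widehat Ah,I)\bigr)\to0 .
\]
\item[(ii)] (Efficiency.) For every regular sequence $\Lambda_n$ there is $e_n\to0$ such that, wpa1 uniformly over $\mathcal P(\Lambda_n)$,
\begin{equation}\label{eff}
|\widehat Af|^2\ge(1-e_n)\|S_nf\|_W^2-e_n\|f\|_s^2\quad\text{for all }f\in\mathbb H .
\end{equation}
When \eqref{eff} holds, a Markov kernel maps $\mathcal G(\widehat A)$ to $\mathcal G(\sqrt{1-e_n}\,S_n)$ with total variation error at most $C_{\mathcal H}\sqrt{e_n}$, uniformly over $\mathcal H$.
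\end{enumerate}
\end{theorem}

\begin{remark}[The meaning of equivalence]
Theorems~\ref{thm:lower} and~\ref{thm:upper} differ from Le Cam's definition in two respects. They allow a factor $1+o(1)$ in the sample size. They also treat the law of $U$ given $(X,W)$ as a nuisance parameter: the upper bound is uniform in it, and the lower bound uses a least favorable mixture. In another respect the result is stronger than equivalence for a given design, since $(\widehat A,Z)$ is design-free.
\end{remark}

\subsection{Sharpness of the Threshold}

\begin{theorem}\label{thm:sharp}
Let $\{\psi_j\}$ be the cosine basis on $[0,1]^{d_x}$, ordered by frequency. Let $b^K$ be an orthonormal basis of the sieve in Proposition~\ref{prop}. Let $a>1/2$, $\kappa\ge1$ and $0<s<\kappa/2$. There are a constant $c>0$, functions $h_n\in\mathcal H$, and finite sets $\mathcal D_n$ of designs such that the following hold.
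\begin{enumerate}
\item[(i)] All these designs have $\sigma=1$ and the same $T^*T$. They satisfy \eqref{link} with $\nu_j=j^{-a}$, and \eqref{sieve}, uniformly.
\item[(ii)] If $\Lambda\in\mathcal D_n$ is known, $n$ observations suffice to test $h=0$ against $h=h_n$ with error probabilities that tend to zero uniformly over $\mathcal P(\Lambda)$. Also, $\|S_nh_n\|_W\to\infty$.
\item[(iii)] For any tests of these hypotheses based on $\lfloor n^{1+c}\rfloor$ observations, the sum of the two maximal error probabilities over $\bigcup_{\Lambda\in\mathcal D_n}\mathcal P(\Lambda)$ is at least $1-o(1)$.
\end{enumerate}
\end{theorem}

A design-free pair $(\widehat A,Z)$ with the two properties in Theorem~\ref{thm:upper} along these designs would have $|\widehat Ah_n|\to\infty$. This contradicts (iii). Hence $p=\kappa d_x/2$ is the exact threshold; we do not settle the case of equality. Taking $\kappa$ slightly above $2s$ in the proof of Proposition~\ref{prop} also shows that the exponent $1+\delta$ in Definition~\ref{def:reg} cannot be replaced by any number below one. The obstruction is a problem of many weak instruments (Chao and Swanson, 2005) for a single high-frequency coefficient of $h$.

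\section{Adaptive Inference}\label{sec:inference}

Throughout this section $s>1/2$, and procedures may be randomized. Given a regular sequence $\Lambda_n$, an \emph{oracle} is any procedure that may use $\Lambda_n$ and is based on $\lfloor cn\rfloor$ observations. The constant $c<1$ may be arbitrarily close to one.

\subsection{Adaptive Testing of Arbitrary Hypotheses}

Let $\mathcal H_0$ and $\mathcal H_1(1)\supset\mathcal H_1(2)\supset\cdots$ be arbitrary subsets of $\mathcal H$, which may depend on $n$. The leading example is $\mathcal H_1(k)=\{h\in\mathcal H:\dist(h,\mathcal H_0)\ge k/n\}$, for any distance.

\begin{theorem}\label{thm:test}
For any $\alpha,\beta\in(0,1)$ there is a design-free test $\widehat{\mathtt T}_n$ such that
\begin{equation}\label{size}
\limsup_{n\to\infty}\ \sup_{(\mathrm P,h)\in\mathcal P,\ h\in\mathcal H_0}\mathrm P(\widehat{\mathtt T}_n=1)\le\alpha
\end{equation}
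and the following holds for every regular sequence $\Lambda_n$ and all integers $k_n$. Suppose that some oracle test of $\mathcal H_0$ against $\mathcal H_1(k_n)$ has maximal type I and type II errors over $\mathcal P(\Lambda_n)$ whose upper limits are less than $\alpha$ and $\beta$, respectively. Then
\[
\limsup_{n\to\infty}\ \sup_{(\mathrm P,h)\in\mathcal P(\Lambda_n),\ h\in\mathcal H_1(k_n)}\mathrm P(\widehat{\mathtt T}_n=0)\le\beta .
\]
\end{theorem}

The test does not use $k_n$. For every regular design, it finds the smallest separation that an oracle can detect. There is no restriction on the complexity of $\mathcal H_0$, and \eqref{size} holds for arbitrarily weak instruments.

Adaptation to smoothness is a special case. One takes for $\mathcal H_1(k)$ a union of alternatives over a range of smoothness indices, each with its own separation. The price of adaptation in the NPIV model is therefore the same as in the Gaussian model, where it has been studied by Ingster, Sapatinas, and Suslina (2012).

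\subsection{Exact Minimax Power Under a Simple Null Hypothesis}

Consider testing $h=0$ against $\{h\in\mathcal H:\|h\|\ge r_n\}$. Define
\begin{equation}\label{un}
u_n(r)=2^{-1/2}\inf\bigl\{\|\Cov(S_nf)\|_F:\ \E\|f\|_s^2\le C_{\mathcal H}^2,\ \E\|f\|^2\ge r^2\bigr\},
\end{equation}
where $f$ ranges over centered Gaussian elements of $\mathbb H$. This is a convex program in the covariance of $f$. Let $\Phi$ be the standard normal distribution function and $z_{1-\alpha}=\Phi^{-1}(1-\alpha)$.

\begin{corollary}\label{cor:simple}
Let $\Lambda_n$ be regular. Suppose that $\omega_n=o(r_n)$, $u_n(r_n)\to u\in(0,\infty)$ and $u_n(2r_n)=O(1)$. Every test with asymptotic level $\alpha$ over $\mathcal P(\Lambda_n)$ has minimal power over $\mathcal P(\Lambda_n)$ at most
\[
\Phi(u-z_{1-\alpha})+o(1).
\]
This power is attained by a design-free test that satisfies \eqref{size}.
\end{corollary}

\begin{example}[Mildly ill-posed models]
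Suppose first that the functions $\sigma^{-1}T\psi_j$ are orthogonal with norms $(1+o(1))\iota j^{-a}$. Then \eqref{un} is minimized by a diagonal covariance, and reduces to the extremal problem of Ermakov (1990) and Ingster, Sapatinas, and Suslina (2012). With $q=4a+1$, its value as $r\to0$ is
\[
u_n(r)^2=(1+o(1))\,n^2\iota^4r^4\,\frac{q(q+2s)}{q+4s}\left(\frac{q\,r^2}{(q+4s)C_{\mathcal H}^2}\right)^{q/(2s)} .
\]
In general, $u_n$ is monotone in $S_n^*S_n$. Hence \eqref{link} with $\nu_j=j^{-a}$ gives $u_n(r)\asymp nr^{(4s+4a+1)/(2s)}$ without orthogonality. Since $\omega_n=O(n^{-s/(2s+2a)})$, Corollary~\ref{cor:simple} gives the exact power at the rate $r_n\asymp n^{-2s/(4s+4a+1)}$ found by Breunig and Chen (2024).
\end{example}

\subsection{Testing Monotonicity}

\begin{corollary}\label{cor:mono}
Let $d_x=1$ and $s\ge1$, let $\{\psi_j\}$ be the cosine basis, and let $\mathcal H_0$ be the set of nondecreasing functions in $\mathcal H$. Let $\Lambda_n$ be regular and satisfy \eqref{link} with $\nu_j=j^{-a}$. Put $\bar r_n=n^{-s/(2s+2a+1)}$, and consider alternatives $\{h\in\mathcal H:\dist(h,\mathcal H_0)\ge r_n\}$ in $L^2$ distance.
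\begin{enumerate}
\item[(i)] If $r_n=o(\bar r_n(\log n)^{-5})$, the sum of the two maximal error probabilities of any test over $\mathcal P(\Lambda_n)$ is at least $1-o(1)$.
\item[(ii)] If $r_n=C\bar r_n$ with $C$ large enough, the test of Theorem~\ref{thm:test} has type II error at most $\beta+o(1)$.
\end{enumerate}
\end{corollary}

Here $\bar r_n$ is the minimax rate of estimation. Juditsky and Nemirovski (2002) discovered this phenomenon in the direct white noise model, and part (i) uses their moment matching. Theorem 4.2 of Breunig and Chen (2024) gives the polynomially faster rate $(\sqrt{\log\log n}/n)^{2s/(4s+4a+1)}$ for convex nulls that satisfy their Assumption 5. By part (i), that conclusion cannot hold for monotonicity.

\subsection{Estimation and Confidence Sets}

\begin{theorem}\label{thm:dec}
(i) For any sequence of loss functions $\ell_n(h,\cdot)$ with values in $[0,1]$, there is a design-free decision rule with the following property. For every regular $\Lambda_n$, its maximal risk over $\mathcal P(\Lambda_n)$ exceeds that of any oracle rule by at most $o(1)$.

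(ii) Let $d$ be a continuous seminorm on $\mathbb H$. There is a design-free $d$-ball, with radius $\widehat r_n$, that covers $h$ with asymptotic probability at least $1-\alpha$ uniformly over $\mathcal P$ and has the following property. Suppose that $\Lambda_n$ is regular and some oracle estimator $\widetilde h$ satisfies $\limsup_n\sup_{\mathcal P(\Lambda_n)}\mathrm P(d(\widetilde h-h)>r_n)<\alpha$. Then $\widehat r_n\le r_n+e^{-n}$ wpa1 uniformly over $\mathcal P(\Lambda_n)$.
\end{theorem}

Part (ii) covers $L^2$ balls, uniform bands, and intervals for linear functionals. All these results are asymptotic. The transformation uses many sample splits, and we make no claim about its behavior in small samples.

\appendix
\section{Proofs of the Results in Section~\ref{sec:equiv}}\label{app:A}

The letter $C$ denotes constants that do not depend on $n$ or $K$. For a vector $v$ and a symmetric matrix $V$ with $\|V\|\le1/2$, Pinsker's inequality gives
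\begin{equation}\label{tv}
\TV\bigl(\mathcal N(v,I),\mathcal N(0,I)\bigr)\le|v|,\qquad
\TV\bigl(\mathcal N(0,I+V),\mathcal N(0,I)\bigr)\le\|V\|_F .
\end{equation}
For $s>1/2$ and $t\ge1$, summation by parts gives
\begin{equation}\label{abel}
\sum_j\frac{\psi_j(x)^2}{t+j^{2s}}\le C_0\sum_j\frac1{t+j^{2s}}\le Ct^{-1+1/(2s)} .
\end{equation}
From \eqref{abel}, Assumption~\ref{A1}(ii) and Bessel's inequality, we have
\begin{equation}\label{basic}
\|f\|_\infty\le C\|f\|_s,\qquad \E[f(X)^2|W]\le C_0\|f\|^2,\qquad \sum_j\|T\psi_j\|_W^2\le C_0 .
\end{equation}
We use two published inequalities.

\emph{Matrix Bernstein inequality} (Tropp, 2012, Theorem 1.6). Let $M_i$ be independent centered $d_1\times d_2$ matrices with $\|M_i\|\le R$. Let $v$ bound both $\|\sum\E M_iM_i'\|$ and $\|\sum\E M_i'M_i\|$. Then $\mathrm P(\|\sum M_i\|\ge x)\le(d_1+d_2)\exp\{-x^2/(2v+2Rx/3)\}$.

\emph{Wasserstein central limit theorem} (Bonis, 2020, Theorem 1). Let $\chi_1,\dots,\chi_k$ be i.i.d.\ in $\mathbb R^J$ with mean zero, identity covariance and finite fourth moments. The quadratic Wasserstein distance between the law of $k^{-1/2}\sum\chi_i$ and $\mathcal N(0,I)$ is at most $14J^{1/4}\|\E[\chi_1\chi_1'|\chi_1|^2]\|_F^{1/2}k^{-1/2}$.

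\begin{lemma}\label{lem:compare}
Let $A$ and $\widetilde A$ be bounded operators on $\mathbb H$ with $\|\widetilde Af\|^2\le\|Af\|^2+\lambda^2\|f\|_s^2$ for all $f$. Then a Markov kernel maps $\mathcal G(A)$ to $\mathcal G(\widetilde A)$ with total variation error at most $\lambda\|h\|_s$.
\end{lemma}

\begin{proof}
The map $(Af,\lambda f)\mapsto\widetilde Af$ is well defined and extends to a contraction $(x,y)\mapsto C_1x+C_2y$. Apply $C_1$ to the observation and add independent Gaussian noise with covariance $I-C_1C_1^*$. The result has identity covariance and mean $\widetilde Ah-\lambda C_2h$. Now use \eqref{tv}.
\end{proof}

\begin{lemma}\label{lem:clt}
Let $J\le K$. Let $\zeta_1,\dots,\zeta_k$ be independent copies of $\zeta=g(W)e\in\mathbb R^J$, where $|g|^2\le CK$, $\E[gg']\preceq CI$ and $\E[e^4|W]\le C$. Let $G\sim\mathcal N(0,\Gamma)$ be independent of them, with $C^{-1}I\preceq\Gamma\preceq I$. Then the law of $k^{-1/2}\sum(\zeta_i-\E\zeta)+G$ is within $C'\sqrt{JK/k}$ of $\mathcal N(0,\Cov\zeta+\Gamma)$ in total variation, where $C'$ depends only on $C$.
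\end{lemma}

\begin{proof}
Write $G=k^{-1/2}\sum_{i=1}^kG_i+G_0$ with independent $G_i\sim\mathcal N(0,\Gamma/2)$. The eigenvalues of $\Sigma=\Cov\zeta+\Gamma/2$ are bounded away from zero and infinity. Put $\chi_i=\Sigma^{-1/2}(\zeta_i-\E\zeta+G_i)$. Uniformly over unit vectors $v$, we have $\E(v'\zeta)^2=O(1)$, and each of
\[
\E|\zeta|^2,\qquad \E[(v'\zeta)^2|\zeta|^2],\qquad \E[(v'G_1)^2|G_1|^2]
\]
is $O(K)$. Hence $\E[\chi_1\chi_1'|\chi_1|^2]$ has operator norm $O(K)$ and Frobenius norm $O(K\sqrt J)$. By Bonis's theorem, $k^{-1/2}\Sigma^{1/2}\sum\chi_i$ can be coupled with an $\mathcal N(0,\Sigma)$ vector at expected distance $O(\sqrt{JK/k})$. Add $G_0$ to both, and apply \eqref{tv} conditionally on the coupled pair.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
For every $j$ we have $n\nu_j^2+j^{2s}\ge J_n^{2s}$, so $\omega_n\le CJ_n^{-s}$. Let $J'=\lceil J_n\log J_n\rceil$ and $K_n=K(J')$. Then $K_n=O((J_n\log J_n)^\kappa)$. Since $\kappa<2s$, we get $K_n^{1+\delta}\omega_n^2\to0$ for small $\delta$.

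By \eqref{link} and the definition of $J_n$,
\[
\sqrt n\,\|T(f-\Pi_{J'}f)\|_W\le C\sqrt n\,\nu_{J_n+1}(J')^{-s}\|f\|_s=o(1)\|f\|_s .
\]
Together with \eqref{sieve}, this gives $g_0\in\mathcal B_{K_n}$ with $\|\sqrt n\,Tf-g_0\|_W=o(1)\tn f$, uniformly in $f$. Let $\bar\sigma$ be constant on each cube of the sieve and converge uniformly to $\sigma$. Then $g=\bar\sigma^{-2}g_0$ belongs to $\mathcal B_{K_n}$ and $\|S_nf-\sigma g\|_W=o(1)\tn f$. Thus $\rho_{n,K_n}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We use only that $\rho_{n,K_n}\to0$ and $K_n\omega_n^2\to0$. Replacing $n$ by $\lfloor cn\rfloor$ changes $\omega_n$ and $\rho_{n,K}$ by bounded factors. We may therefore take $c=1$ and $c'=1+3\epsilon$. Write $S=S_n$, $K=K_n$ and $\rho=\rho_{n,K}$.

The operator $S$ is compact by \eqref{basic}. The subspace on which $Sf\perp\sigma\mathcal B_K$ has codimension at most $K$. On this subspace $\|Sf\|_W\le\rho\tn f$. Hence
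\begin{equation}\label{tailS}
\|S(I-\Pi)\|=\lambda_{K+1}(S)\le\rho(1-\rho^2)^{-1/2}\to0,
\end{equation}
where $\Pi$ is the projection in $\mathbb H$ onto the $K$ leading right singular vectors of $S$. By Lemma~\ref{lem:compare}, we can split the observation into independent observations from $\mathcal G(\sqrt\epsilon S)$ and $\mathcal G(\sqrt{1+2\epsilon}\,S)$.

\textbf{Step 1:} Project the first observation onto the range of $S\Pi$. Let $\widetilde h$ be the least squares estimator over $\mathcal H$ based on this projection, and put $\theta=h-\widetilde h$. The projected noise has dimension at most $K$, so $\E\|S\Pi\theta\|_W^2\le4K/\epsilon$. By \eqref{tailS} and $\|\theta\|_s\le2C_{\mathcal H}$, we get $\E\tn\theta^2\le CK$. Therefore $\E\|\theta\|^2\le CK\omega_n^2\to0$.

\textbf{Step 2:} Draw $(X_i,W_i)$, $i\le n$, independently from the design. Let $\phi_1,\dots,\phi_K$ be a basis of the range of $\Pi$ that is orthonormal for $\tn\cdot$, and put $v(w)=(\sigma^{-1}T\phi_k(w))_{k\le K}$. By \eqref{basic}, $|v(w)|\le C\omega_n$. Also $n\E|v(W)|^2\le K$. Hence
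\[
\E\Bigl\|\sum_iv(W_i)v(W_i)'-n\E[v(W)v(W)']\Bigr\|_F^2\le n\E|v(W)|^4\le CK\omega_n^2\to0 .
\]
Let $\tau=\sigma/\sqrt{1+\epsilon}$. It follows that, wpa1,
\[
\sum_i\bigl(\tau^{-1}T\Pi f\bigr)(W_i)^2\le(1+2\epsilon)\|Sf\|_W^2+o(1)\|f\|_s^2\quad\text{for all }f .
\]
Moreover, $\E\sum_i(\tau^{-1}T(I-\Pi)h)(W_i)^2\to0$ by \eqref{tailS}. Apply Lemma~\ref{lem:compare} to the second observation, conditionally on the $W_i$, and then use \eqref{tv}. Up to $o(1)$ in total variation, this generates
\[
y_i=\tau(W_i)^{-1}Th(W_i)+e_i,\qquad i\le n,
\]
where the $e_i$ are independent standard normals, independent of $\widetilde h$ and of all $(X_i,W_i)$.

\textbf{Step 3:} Put $Y_i=\widetilde h(X_i)-T\widetilde h(W_i)+\tau(W_i)y_i$. Given $\widetilde h$, the triples are i.i.d., and
\[
U_i=Y_i-h(X_i)=T\theta(W_i)-\theta(X_i)+\tau(W_i)e_i .
\]
Thus $\E[U|W]=0$. By \eqref{basic}, $\E[U^2|W]\le\tau^2+C_0\|\theta\|^2$ and $\E[U^4|W]\le3\sigma^4+C\|\theta\|^2$. By Step 1, wpa1 these bounds are at most $\sigma^2$ and $C_0$. On that event the conditional law, paired with $h$, belongs to $\mathcal P(\Lambda_n)$.
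\end{proof}

We turn to Theorem~\ref{thm:upper}. Until the last step of its proof, $\epsilon$ is fixed. Constants and $o(1)$ terms depend only on $\epsilon$, $s$, $C_0$ and $C_{\mathcal H}$. For $K\in\mathcal K_n$, define
\[
Af=\sqrt n\,\E[bf(X)],\qquad t=K^{1+\epsilon},\qquad\eta=K^{-\gamma},\qquad N(f)^2=t\|f\|^2+\|f\|_s^2 .
\]
Since $K\ge\log\log n$, every negative power of $K$ is $o(1)$.

\begin{lemma}\label{lem:conc}
For each $K\in\mathcal K_n$ and each auxiliary block $i$, with probability at least $1-C/K$,
\begin{equation}\label{conc}
|(A_i-A)f|\le\eta N(f)\quad\text{for all }f\in\mathbb H .
\end{equation}
\end{lemma}

\begin{proof}
The functions $\phi_j=(t+j^{2s})^{-1/2}\psi_j$ form an orthonormal basis for the norm $N$. Let $J_1=\lceil K^{3/(2s-1)}\rceil$. Then
\[
\E\sum_{j>J_1}|(A_i-A)\phi_j|^2\le CK\sum_{j>J_1}j^{-2s}\le CK^{-2}.
\]
By Markov's inequality, this sum is at most $\eta^2/4$ with probability at least $1-C/K$.

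Let $\phi=(\phi_j(X))_{j\le J_1}$. On the first $J_1$ coordinates, $A_i-A$ is a sum of $m$ independent copies of $(\sqrt n/m)(b\phi'-\E[b\phi'])$. By \eqref{abel}, $|\phi|^2\le C\eta^4$. As $K\le n$, each summand has norm at most $C\eta^2$. Further,
\[
\|\E[bb'|\phi|^2]\|\le C\eta^4,\qquad \|\E[|b|^2\phi\phi']\|\le CK/t\le C\eta^4 .
\]
By the matrix Bernstein inequality, the norm of the sum exceeds $\eta/2$ with probability at most $(K+J_1)\exp\{-1/(C\eta)\}\le C/K$.
\end{proof}

The elements of $\mathcal K_n$ grow geometrically. Hence, wpa1, \eqref{conc} holds for $i=0$ and all $K\in\mathcal K_n$ simultaneously. From now on we condition on block $0$ in this event. In the next two lemmas $\widehat K$ is assumed to exist, and $K=\widehat K$.

Put $M=I+A_0^*A_0$ and $D=A_0-A$. By \eqref{select}, $N(f)^2\le2\langle f,Mf\rangle_s$. Since $B=M^{-1}A_0^*$, we obtain
\begin{equation}\label{B}
N(Bv)\le\sqrt2|v|,\qquad N(M^{-1}f)\le\sqrt2\|f\|_s,\qquad BA_0=I-M^{-1}.
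\end{equation}
Let $H=DB$. Then $\|H\|\le\sqrt2\eta$ and $H_i-H=(A-A_i)B$. By Lemma~\ref{lem:conc}, wpa1 we have $\|H_i\|\le3\eta$ for all $i\le2L$.

\begin{lemma}\label{lem:debias}
For every $f\in\mathbb H$,
\[
R_1Af=A_0f+r+\sum_{l=1}^LH_1\cdots H_{l-1}(A-A_l)f^{(l)},
\]
where $|r|\le C\eta\|f\|_s$ and $N(f^{(l)})\le CN(f)$. Given $f$, the quantities $r$ and $f^{(l)}$ depend on the data only through block $0$. The same holds for $R_2$, with blocks $L+1,\dots,2L$.
\end{lemma}

\begin{proof}
By \eqref{B}, $HA_0=D-DM^{-1}$. This gives the factorization
\begin{equation}\label{factor}
A=(I-H)A_0-DM^{-1},\qquad \|DM^{-1}\|\le\sqrt2\eta .
\end{equation}
Let $\bar R=\sum_{k=0}^LH^k$. Multiplying \eqref{factor} by $\bar R$ yields $\bar RAf=A_0f+r$ with
\[
r=-H^L(Df-DM^{-1}f)-\bar RDM^{-1}f .
\]
We have $|Df|\le\eta\sqrt{2t}\,\|f\|_s$ and $\eta^L\sqrt t\le1$. Hence $|r|\le C\eta\|f\|_s$.

Next, $H_1\cdots H_k-H^k=\sum_{l\le k}H_1\cdots H_{l-1}(H_l-H)H^{k-l}$. Summing over $k$ gives the stated expansion with
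\[
f^{(l)}=\sum_{k=0}^{L-l}BH^kAf=\sum_{k=0}^{L-l}(BD)^k\bigl(f-M^{-1}f-BDf\bigr).
\]
By \eqref{conc} and \eqref{B}, $N(BDf)\le\sqrt2\eta N(f)$ for all $f$. Thus $N(f^{(l)})\le CN(f)$.
\end{proof}

By \eqref{basic}, any $f$ with $N(f)^4\le Ct$ satisfies
\begin{equation}\label{mom}
\E[f(X)^2|W]\le Ct^{-1/2},\qquad \E[f(X)^4|W]\le C_0\|f\|_\infty^2\|f\|^2\le CN(f)^4/t\le C .
\end{equation}

\begin{lemma}\label{lem:pilot}
Let $\theta=h-\widehat h$, $\Omega=\E[bb'U^2]$ and $\Omega_1=\E[bb'\widehat U^2]$, where $\widehat h$ is held fixed. Then, wpa1,
\[
N(\theta)^4\le t,\qquad\|\theta\|_s\le\eta^{-1/2},\qquad\|\Omega_1-\Omega\|\le Ct^{-1/4},\qquad \Omega+\tfrac\epsilon2I\preceq\widehat\Omega\preceq\Omega+2\epsilon I .
\]
\end{lemma}

\begin{proof}
Write $\sqrt n\,\mathbb E_{2L+1}[bY]=Ah+e_0$. Apply Lemma~\ref{lem:debias} with $f=h$, and put $e_l=(A-A_l)f^{(l)}$. By \eqref{B},
\[
\widehat h-\Pi_{J_0}h=\Pi_{J_0}\Bigl(-M^{-1}h+Br+BR_1e_0+\sum_{l=1}^LBH_1\cdots H_{l-1}e_l\Bigr).
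\]
The projection $\Pi_{J_0}$ is a contraction for $N$, and the first two terms have bounded $N$-norm. Each of $e_0,\dots,e_L$ is centered and independent of the matrix that multiplies it. Each has covariance at most $CI$, because $\E[Y^2|W]\le C$ and $\|f^{(l)}\|^2\le CN(h)^2/t\le C$. The map $\Pi_{J_0}B$ has rank at most $J_0$ and norm at most $\sqrt2$ from $|\cdot|$ to $N$. Therefore
\[
N(\widehat h-\Pi_{J_0}h)^2=O_P(J_0),\qquad
\|\widehat h-\Pi_{J_0}h\|_s^2\le J_0^{2s}t^{-1}N(\widehat h-\Pi_{J_0}h)^2=O_P(1).
\]
Also $N(h-\Pi_{J_0}h)^2\le C(tJ_0^{-2s}+1)\le CJ_0$. Since $s>1/2$, we have $J_0=o(\sqrt t)$. This proves the first two claims.

As $\widehat U=U+\theta(X)$, \eqref{mom} gives $|\E[\widehat U^2-U^2|W]|\le Ct^{-1/4}$ and $\E[\widehat U^4|W]\le C$. The third claim follows. Truncating $\widehat U^2$ at $\log n$ changes $\Omega_1$ by at most $C/\log n$ in norm. The matrix Bernstein inequality applies to $\widehat\Omega$ with $R\le CK(\log n)/n$ and $v\le CK/n$. Since $K\le n^{2s/(2s+1)}$, it gives $\|\widehat\Omega-\epsilon I-\Omega\|=o_P(1)$.
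\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Steps 1 and 2 prove validity for fixed $\epsilon$. Steps 3 and 4 prove efficiency, and Step 5 lets $\epsilon$ tend to zero. Validity is trivial if $\widehat K$ does not exist, so in Steps 1 and 2 we assume that it does. In these two steps we condition on blocks $0,\dots,L$, $2L+1$ and $2L+2$, in the event of Lemma~\ref{lem:pilot}. This fixes $\theta$, $F$ and $\widehat A$, and $\|F\|\le\epsilon^{-1/2}$. The definitions of $J$ and $\mathcal K_n$ give
\begin{equation}\label{JK}
JK/n\le4K^{-\epsilon/2}=o(1).
\end{equation}

\textbf{Step 1:} We show that the noise from the main block is Gaussian. Condition also on $R_2$, which satisfies $\|R_2-I\|\le C\eta$ wpa1. Then $|g|^2\le CK$ and $\E[gg']\preceq CI_J$. The vector $\sqrt n\,\mathbb E_*[g\widehat U]$ has mean $FR_2A\theta$ and covariance $V=(n/n_*)\Cov(g\widehat U)$. By Lemma~\ref{lem:pilot}, $R_2\Omega_1R_2'\preceq\widehat\Omega$ for large $n$. Hence
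\[
V\preceq(1-\epsilon)^{-1}F\widehat\Omega F'=(1-\epsilon)I .
\]
Further, by \eqref{mom} and \eqref{JK},
\[
\|\E\widehat V-V\|_F\le C|\E[g\theta(X)]|^2\le Ct^{-1/2},\qquad
\E\|\widehat V-\E\widehat V\|_F^2\le\frac{C\E|g|^4}m\le\frac{CJK}n=o(1).
\]
Thus $\|\widehat V-V\|_F=o_P(1)$, and $\frac\epsilon2I\preceq I-\widehat V\preceq I$ wpa1. Conditionally on $\widehat V$, apply Lemma~\ref{lem:clt} with $\Gamma=I-\widehat V$, and then \eqref{tv}. After integrating out $\widehat V$ and $R_2$, the law of $Z-\widehat Ah$ is within $o(1)$ of the law of
\begin{equation}\label{inter}
\xi+F(R_2A-A_0)\theta ,
\end{equation}
where $\xi\sim\mathcal N(0,I_J)$ is independent of the data.

\textbf{Step 2:} We remove the error from estimating the operator. By Lemma~\ref{lem:debias} with $f=\theta$, expression \eqref{inter} equals $\xi+Fr+\sum_{l\le L}\Delta_l$, where $|Fr|\le C\sqrt\eta$ and
\[
\Delta_l=FH_{L+1}\cdots H_{L+l-1}(A-A_{L+l})f^{(l)},\qquad N(f^{(l)})^4\le Ct .
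\]
Condition on blocks $L+1,\dots,L+l-1$, in the event that their matrices $H_i$ have norm at most $3\eta$. This fixes $\Delta_1,\dots,\Delta_{l-1}$. By \eqref{mom}, $\Delta_l$ is a centered normalized sum of $m$ terms of the form required in Lemma~\ref{lem:clt}. Its covariance is at most $Ct^{-1/2}I_J$, and so has Frobenius norm at most $C\sqrt{K/t}=o(1)$.

By Lemma~\ref{lem:clt}, \eqref{JK} and \eqref{tv}, the conditional law of $\xi+\Delta_l$ is within $o(1)$ of $\mathcal N(0,I)$. We may therefore delete $\Delta_L,\Delta_{L-1},\dots,\Delta_1$ in turn, and finally $Fr$, at a total cost of $o(1)$. Since $\widehat A$ is a function of the conditioning blocks, convexity of total variation proves (i) for fixed $\epsilon$.

\textbf{Step 3:} We show that enough instruments are selected. Let $(\mathrm P,h)\in\mathcal P(\Lambda)$, and suppose that $K_*\in\mathcal K$ satisfies
\begin{equation}\label{Kstar}
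K_*\ge\log\log n,\qquad K_*^{1+2\epsilon}\omega_n^2\le1,\qquad\rho:=\rho_{n,K_*}\le1/2 .
\end{equation}
By \eqref{basic}, for each $k$ some $j\le k$ has $\|T\psi_j\|_W^2\le C_0/k$. Hence $\omega_n^{-2}\le Cn/k+k^{2s}$. Taking $k=\lceil n^{1/(2s+1)}\rceil$ gives $\omega_n^{-2}\le Cn^{2s/(2s+1)}$. So $K_*\in\mathcal K_n$ for large $n$.

For $K\ge K_*$, let $\Omega_\sigma=\E[\sigma^2bb']$, whose eigenvalues lie in $[C_0^{-2},C_0^2]$. The quantity $|\Omega_\sigma^{-1/2}Af|$ is the norm of the projection of $S_nf$ onto $\sigma\mathcal B_K$. Since the sieves are nested,
\begin{equation}\label{proj}
\|S_nf\|_W^2-\rho^2\tn f^2\le|\Omega_\sigma^{-1/2}Af|^2\le\|S_nf\|_W^2 .
\end{equation}
In particular, $\tn f\asymp|Af|+\|f\|_s$. Now take $K=K_*$. Then $t\|f\|^2\le K^{-\epsilon}\tn f^2$, so \eqref{conc} gives $|(A_0-A)f|\le\sqrt2\eta\tn f$. Consequently,
\[
t\|f\|^2\le CK^{-\epsilon}\bigl(|A_0f|^2+\|f\|_s^2\bigr).
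\]
Thus $K_*$ satisfies \eqref{select} for large $n$, and $\widehat K\ge K_*$.

\textbf{Step 4:} We bound the loss of information. Let $K=\widehat K$. By \eqref{select} and \eqref{conc}, $|Df|\le C\eta(|Af|+|Df|+\|f\|_s)$. Hence $|Df|\le C\eta\tn f$.

By \eqref{basic}, $\|A(I-\Pi_j)\|_F^2\le Cnj^{-2s}$. Since $A\Pi_j$ has rank at most $j$, it follows that $\lambda_{2j+1}(A)^2\le Cnj^{-2s-1}$. Thus $\lambda_{J+1}(A)=o(1)$; it is zero if $J=K$. By \eqref{factor}, also $\lambda_{J+1}(A_0)=o(1)$. The choice of $Q$ now gives
\[
|\widehat Af|\ge(1-\epsilon)|\widehat\Omega^{-1/2}Af|-o(1)\tn f .
\]
By Lemma~\ref{lem:pilot} and $\Omega\preceq\Omega_\sigma$, wpa1 we have $\widehat\Omega\preceq(1+2C_0^2\epsilon)\Omega_\sigma$. Combining this with \eqref{proj}, we find that wpa1
\begin{equation}\label{efffixed}
|\widehat Af|^2\ge\|S_nf\|_W^2-\bigl\{(3+2C_0^2)\epsilon+\rho^2\bigr\}\tn f^2\quad\text{for all }f .
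\end{equation}

\textbf{Step 5:} All bounds above are uniform. So there are increasing integers $n_k$, $k\ge2$, such that the following two statements hold for $\epsilon=1/k$ and $n\ge n_k$. The supremum in (i) is at most $1/k$. For every design and every $K_*$ satisfying \eqref{Kstar}, inequality \eqref{efffixed} holds with probability at least $1-1/k$.

Put $\epsilon_n=1/k$ for $n_k\le n<n_{k+1}$. This proves (i). For a regular sequence, \eqref{Kstar} eventually holds with $K_*=K_n$ and $\epsilon=\epsilon_n$. Then \eqref{efffixed} is \eqref{eff} with $e_n=(3+2C_0^2)\epsilon_n+\rho_{n,K_n}^2$. The last assertion of (ii) follows from Lemma~\ref{lem:compare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Interleaving binary digits identifies dyadic cubes with dyadic intervals. We may therefore take $W$ uniform on $[0,1]$. In this proof, $J=\lfloor(n/\log n)^{1/(2s+2a)}\rfloor$ and $h_n=C_{\mathcal H}J^{-s}\psi_J$.

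\textbf{Step 1:} We construct the designs. For $j\ge2$, let $e_j$ be $\pm\sqrt2$ times the $(j-1)$th Walsh function, rescaled to $[0,1/2)$, and zero elsewhere. These functions are orthonormal and have mean zero. The function $e_j$ is constant on dyadic intervals of length at least $1/(4j)$. The signs can be chosen so that, for every $l\ge1$,
\[
\sup_{x,w}\Bigl|\sum_{2^l\le j<2^{l+1}}j^{-a}\psi_j(x)e_j(w)\Bigr|\le C\sqrt l\,2^{l(1/2-a)} .
\]
Indeed, take random signs, and apply Hoeffding's inequality with a union bound over the $O(2^l)$ intervals in $w$ and a grid of mesh $4^{-l}$ in $x$. The sum has Lipschitz constant $O(2^{l(2-a)})$ in $x$, so the grid suffices. The bounds are summable in $l$ because $a>1/2$.

We now redefine the single function $e_J$. Divide $[1/2,1)$ into $K'$ equal cells, where $K'\in[J^\kappa,2J^\kappa)$ is a power of two. For $v\in\{-1,1\}^{K'}$, let $e_J$ equal $\sqrt2v_k$ on the left half of cell $k$, $-\sqrt2v_k$ on its right half, and zero on $[0,1/2)$. Let $X$ given $W=w$ have density
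\[
1+c_0\sum_{j\ge2}j^{-a}\psi_j(x)e_j(w).
\]
For a small constant $c_0$, this lies in $[1/2,3/2]$. Let $\mathcal D_n$ be the set of these designs as $v$ varies, with $\sigma=1$. We have $T\psi_1=1$ and $T\psi_j=c_0j^{-a}e_j$ for $j\ge2$, and these functions are orthogonal. Also $T\Psi_j\subset\mathcal B_K$ whenever $K\ge Cj^\kappa$. This proves (i).

\textbf{Step 2:} The statistic $n^{-1/2}\sum_ie_J(W_i)Y_i$ has bounded variance. Its mean is zero under $h=0$. Under $h=h_n$, its mean is $\|S_nh_n\|_W\asymp\sqrt{\log n}$. This proves (ii).

\textbf{Step 3:} Draw $v$ uniformly, and then draw $n'=\lfloor n^{1+c}\rfloor$ observations with $Y=Th(W)+e$, where $e\sim\mathcal N(0,1/2)$ is independent of $(X,W)$. For $h\in\{0,h_n\}$ and large $n$, these laws belong to the model. The regressors and instruments have the same joint law under both hypotheses. Given all of them, the $v_k$ are independent, with means $\bar v_k$, say.

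Let $n_k$ be the number of $W_i$ in cell $k$. By Pinsker's inequality, $\E[\bar v_k^2|W_1,\dots,W_{n'}]$ is at most twice the conditional mutual information between $v_k$ and the $X_i$ in that cell. Each of these $X_i$ has density $1\pm\sqrt2c_0J^{-a}\psi_J$. Hence
\[
\E[\bar v_k^2|W_1,\dots,W_{n'}]\le Cn_kJ^{-2a}.
\]
Put $a_k=4c_0^2C_{\mathcal H}^2n_kJ^{-2s-2a}$. Given the regressors and instruments, the likelihood ratio of the $Y_i$ in cell $k$ has second moment $\cosh a_k+\bar v_k^2\sinh a_k$ under $h=0$. The logarithm of this quantity bounds the conditional Kullback--Leibler divergence, and it is at most $a_k^2/2+\bar v_k^2a_k$. Observations with $W_i<1/2$ contribute nothing. The divergence between the two mixtures is therefore at most
\[
CJ^{-2s-4a}\sum_k\E n_k^2\le CJ^{-2s-4a}\bigl(n'+n'^2J^{-\kappa}\bigr)\le Cn^{2c}(\log n)^2\bigl(J^{-2a}+J^{2s-\kappa}\bigr).
\]
This tends to zero for small $c>0$, which proves (iii).
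\end{proof}

\section{Proofs of the Results in Section~\ref{sec:inference}}\label{app:B}

We round $\widehat A$, within $1/n$ in operator norm, to an element of a fixed countable set. This preserves Theorem~\ref{thm:upper}. Any assignment of a rule in $\mathcal G(A)$ to each value $A$ of $\widehat A$ then defines a measurable, design-free procedure. We use two consequences of Section~\ref{sec:equiv}.

\begin{enumerate}
\item[(a)] By Theorem~\ref{thm:upper}(i), the risk of such a procedure under a bounded loss equals the expectation of its risk in $\mathcal G(\widehat A)$, up to $o(1)$ uniformly over $\mathcal P$.
\item[(b)] Let $\Lambda_n$ be regular. By Theorem~\ref{thm:lower}, an oracle rule induces a rule in $\mathcal G(\sqrt{c'}S_n)$ for some $c'<1$. Its risk at $h$ is at most the largest oracle risk over $\{\mathrm P:(\mathrm P,h)\in\mathcal P(\Lambda_n)\}$, plus $o(1)$. By Theorem~\ref{thm:upper}(ii) and Lemma~\ref{lem:compare}, any rule in $\mathcal G(\sqrt{c'}S_n)$ in turn induces a rule in $\mathcal G(A)$ with the same risk up to $o(1)$. These statements are uniform in $h$ and in all $A$ that satisfy \eqref{eff}.
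\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
For each $A$, let $k(A)$ be the least $k$ for which $\mathcal G(A)$ has a level $\alpha$ test with type II error at most $\beta$ on $\mathcal H_1(k)$. Choose such a test. If there is no such $k$, never reject. Let $\widehat{\mathtt T}_n$ apply the test chosen for $\widehat A$ to $Z$. Then (a) gives \eqref{size}.

By (b) and the strict inequalities assumed for the oracle, $k(\widehat A)\le k_n$ wpa1 uniformly over $\mathcal P(\Lambda_n)$. The alternatives are nested, so (a) gives the bound on the type II error.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
For (i), choose in each $\mathcal G(A)$ a rule whose maximal risk is within $1/n$ of the minimax risk. For (ii), choose a ball of nonrandom radius with coverage at least $1-\alpha$ over $\mathcal H$, whose radius is within $e^{-n}$ of the infimum of such radii. In both cases, apply (a) and (b).
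\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
Replacing $S_n$ by $\sqrt cS_n$ multiplies $u_n$ by $c$ and preserves the assumptions. It therefore suffices to show that the maximin power in $\mathcal G(S_n)$ tends to $\Phi(u-z_{1-\alpha})$. Indeed, Theorem~\ref{thm:lower} with $c=1$ and $c'\downarrow1$ then gives the bound on power. A level $\alpha$ test in $\mathcal G(\widehat A)$ that is maximin within $1/n$ attains the bound, by (a) and (b) with $c'\uparrow1$.

\textbf{Step 1:} The infimum in \eqref{un} is attained, because the feasible covariances form a weak$^*$ compact set of trace class operators and the objective is lower semicontinuous. The function $x\mapsto u_n(r_n\sqrt x)$ is convex, nondecreasing and uniformly bounded on $[0,4]$. It is therefore Lipschitz on $[0,2]$, uniformly in $n$.

Let $f$ be a minimizer for some $r^2\in[r_n^2,2r_n^2]$, and put $\Gamma=\Cov(S_nf)$. Suppose that $f=f'+f''$ with independent centered Gaussian summands, where $f'$ lies in a subspace of dimension $k$. Then $\Cov(S_nf')\preceq\Gamma$ has rank at most $k$, so
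\begin{equation}\label{lowrank}
\E\|f'\|^2\le\omega_n^2\bigl(\sqrt k\|\Gamma\|_F+C_{\mathcal H}^2\bigr)\le C\sqrt k\,\omega_n^2 .
\end{equation}
Take for $f'$ the conditional mean of $f$ given the first principal component of $S_nf$. Then $f''$ is feasible for a radius $r(1-o(1))$, and $\|\Cov(S_nf'')\|_F^2=\|\Gamma\|_F^2-\|\Gamma\|^2$. The Lipschitz property forces $\|\Gamma\|\to0$.

\textbf{Step 2:} Let $r=r_n$. If $h$ is in the alternative, the product of $h$ and a standard normal variable is feasible in \eqref{un}. Since $\Gamma$ is the element of least norm in a convex set, $\langle S_nh,\Gamma S_nh\rangle_W\ge\|\Gamma\|_F^2$.

Let $\gamma_k$ be the eigenvalues of $\Gamma$, and let $y_k$ be the corresponding coordinates of the observation. Consider the statistic $\sum_k\gamma_k(y_k^2-1)/(\sqrt2\|\Gamma\|_F)$. It is the sum of three terms. The first involves only the noise, and is asymptotically standard normal by Step 1. The second is the mean $m(h)$, which is zero under the null and at least $u_n(r_n)$ under the alternative. The third is centered, with variance at most $C\|\Gamma\|m(h)$. Rejecting above $z_{1-\alpha}$ thus has level $\alpha+o(1)$ and power at least $\Phi(u-z_{1-\alpha})-o(1)$.

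\textbf{Step 3:} Fix $\delta\in(0,1/3)$ and take a minimizer for $r^2=(1+3\delta)r_n^2$. Remove its first $k_n$ principal components in $\mathbb H$, where $k_n\to\infty$ and $\sqrt{k_n}\,\omega_n^2=o(r_n^2)$. Divide the remainder by $\sqrt{1+\delta}$ and call the result $\widetilde f$.

The variable $\|\widetilde f\|_s^2$ has mean at most $C_{\mathcal H}^2/(1+\delta)$ and variance $O(1/k_n)$. By \eqref{lowrank}, $\E\|\widetilde f\|^2\ge(1+\delta)r_n^2$ for large $n$. By \eqref{lowrank} with $k=1$, the variance of $\|\widetilde f\|^2$ is at most $C\omega_n^2\E\|\widetilde f\|^2$. So $\widetilde f$ lies in the alternative wpa1.

Under this prior, the observation is $\mathcal N(0,I+\widetilde\Gamma)$ with $\|\widetilde\Gamma\|\to0$ and $\widetilde u:=\|\widetilde\Gamma\|_F/\sqrt2\le u+C\delta+o(1)$. Under the null, the log-likelihood ratio is asymptotically $\mathcal N(-\widetilde u^2/2,\widetilde u^2)$. By the Neyman--Pearson lemma, the minimal power is at most $\Phi(u+C\delta-z_{1-\alpha})+o(1)$. Let $\delta\downarrow0$.
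\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mono}]
Let $J=\lceil n^{1/(2s+2a+1)}\rceil$.

For (ii), fix $c<1$. By \eqref{link} and Lemma~\ref{lem:compare}, $\mathcal G(\sqrt cS_n)$ generates independent observations $\mathcal N(h_j,Cj^{2a}/n)$. The first $J$ of them estimate $h$ with mean squared error $O(\bar r_n^2)$. Reject when this estimate is at distance more than $r_n/2$ from $\mathcal H_0$. If $r_n/\bar r_n$ is a large constant, the two errors are below $\alpha/2$ and $\beta/2$. The proof of Theorem~\ref{thm:test} now applies.

For (i), Theorem~\ref{thm:lower} reduces the claim to $\mathcal G(\sqrt2S_n)$. Choose an even integer $q\ge\max(s,a)$. Choose a smooth function $\chi$ with compact support in $(0,1)$, scaled so that $\varphi=\chi^{(q)}$ satisfies $\min\varphi'=-1$. Let $h_*$ be smooth, nondecreasing and constant near the endpoints, with $h_*'=1$ on $[1/4,3/4]$. Define
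\[
g_v(x)=\sum_kv_k\varphi(Jx-k),\qquad h_v=c_1J^{-s}(Jh_*+g_v),
\]
where $k$ runs over the cells $[k/J,(k+1)/J]$ contained in $[1/4,3/4]$.

Integration by parts gives $\sum_jj^{2z}\langle g_v,\psi_j\rangle^2\le CJ^{2z-1}|v|^2$ for $z=\pm q$. H\"older's inequality extends this to $z=s$ and $z=-a$. Since $s\ge1$, for a small constant $c_1$ we have $h_v\in\mathcal H$ whenever $\max_k|v_k|\le2$. We also have $\sqrt2\,c_1J^{-s}\|S_ng_v\|_W\le|v|$ for all $v$. As in Lemma~\ref{lem:compare}, the observation can then be generated from $\mathcal N(v,I)$.

Let $\ell=\lceil\log n\rceil$ and $\tau=1/(4\ell^2)$. There are probability measures $\pi_0$ on $[0,1]$ and $\pi_1$ on $[0,1]\cup\{1+\tau\}$ that have the same first $\ell$ moments and satisfy $\pi_1\{1+\tau\}\ge1/2$. This is a lemma of Juditsky and Nemirovski (2002), in the form used by Blanchard, Carpentier, and Gutzeit (2018) for the orthant. Expanding the Gaussian likelihood ratio in Hermite polynomials gives
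\[
\TV\bigl(\pi_0*\mathcal N(0,1),\pi_1*\mathcal N(0,1)\bigr)\le\Bigl(\sum_{i>\ell}4^i/i!\Bigr)^{1/2}=o(1/n).
\]
So the two product priors on $v$ are asymptotically indistinguishable.

Under $\pi_0$, the function $h_v$ is nondecreasing. Under $\pi_1$, wpa1 at least a third of the $v_k$ equal $1+\tau$. In each such cell, $h_v'\le-c_1J^{1-s}\tau/2$ on an interval of length at least $\tau/(CJ)$. A function with slope at most $-\lambda$ on an interval of length $l$ has squared distance at least $\lambda^2l^3/12$ from every nondecreasing function on that interval. Summing over the cells gives
\[
\dist(h_v,\mathcal H_0)\ge C^{-1}J^{-s}\tau^{5/2}\asymp\bar r_n(\log n)^{-5},
\]
which proves (i).
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABH} Agarwal, N., B. Bullins, and E. Hazan (2017): ``Second-order stochastic optimization for machine learning in linear time,'' \emph{Journal of Machine Learning Research}, 18(116), 1--40.

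\bibitem{AM} Andrews, I., and A. Mikusheva (2022): ``Optimal decision rules for weak GMM,'' \emph{Econometrica}, 90, 715--748.

\bibitem{AK} Angrist, J. D., and A. B. Krueger (1995): ``Split-sample instrumental variables estimates of the return to schooling,'' \emph{Journal of Business and Economic Statistics}, 13, 225--235.

\bibitem{BCG} Blanchard, G., A. Carpentier, and M. Gutzeit (2018): ``Minimax Euclidean separation rates for testing convex hypotheses in $\mathbb R^d$,'' \emph{Electronic Journal of Statistics}, 12, 3713--3735.

\bibitem{Bo} Bonis, T. (2020): ``Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem,'' \emph{Probability Theory and Related Fields}, 178, 827--860; arXiv:1905.13615.

\bibitem{BC} Breunig, C., and X. Chen (2024): ``Adaptive, rate-optimal hypothesis testing in nonparametric IV models,'' \emph{Econometrica}, 92, 2027--2067; arXiv:2006.09587.

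\bibitem{BL} Brown, L. D., and M. G. Low (1996): ``Asymptotic equivalence of nonparametric regression and white noise,'' \emph{Annals of Statistics}, 24, 2384--2398.

\bibitem{Ca} Carter, A. V. (2007): ``Asymptotic approximation of nonparametric regression experiments with unknown variances,'' \emph{Annals of Statistics}, 35, 1644--1673.

\bibitem{Ch} Chamberlain, G. (1987): ``Asymptotic efficiency in estimation with conditional moment restrictions,'' \emph{Journal of Econometrics}, 34, 305--334.

\bibitem{CS} Chao, J. C., and N. R. Swanson (2005): ``Consistent estimation with a large number of weak instruments,'' \emph{Econometrica}, 73, 1673--1692.

\bibitem{CC} Chen, X., and T. M. Christensen (2018): ``Optimal sup-norm rates and uniform inference on nonlinear functionals of nonparametric IV regression,'' \emph{Quantitative Economics}, 9, 39--84.

\bibitem{CCK} Chen, X., T. M. Christensen, and S. Kankanala (2025): ``Adaptive estimation and uniform confidence bands for nonparametric structural functions and elasticities,'' \emph{Review of Economic Studies}, 92, 162--196.

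\bibitem{CR} Chen, X., and M. Reiss (2011): ``On rate optimality for ill-posed inverse problems in econometrics,'' \emph{Econometric Theory}, 27, 497--521.

\bibitem{Er} Ermakov, M. S. (1990): ``Minimax detection of a signal in a Gaussian white noise,'' \emph{Theory of Probability and Its Applications}, 35, 667--679.

\bibitem{HH} Hall, P., and J. L. Horowitz (2005): ``Nonparametric methods for inference in the presence of instrumental variables,'' \emph{Annals of Statistics}, 33, 2904--2929.

\bibitem{HLS} Han, S., S. Lane, and S. Sokullu (2026): ``Weak identification in nonparametric instrumental variables models,'' arXiv:2612.39251.

\bibitem{ISS} Ingster, Y. I., T. Sapatinas, and I. A. Suslina (2012): ``Minimax signal detection in ill-posed inverse problems,'' \emph{Annals of Statistics}, 40, 1524--1549.

\bibitem{JMR} Jirak, M., A. Meister, and A. Rohde (2026): ``Asymptotic equivalence for nonparametric additive regression,'' arXiv:2602.10274.

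\bibitem{JN} Juditsky, A., and A. Nemirovski (2002): ``On nonparametric tests of positivity/monotonicity/convexity,'' \emph{Annals of Statistics}, 30, 498--527.

\bibitem{Me} Meister, A. (2011): ``Asymptotic equivalence of functional linear regression and a white noise inverse problem,'' \emph{Annals of Statistics}, 39, 1471--1495.

\bibitem{Ne} Newey, W. K. (1990): ``Efficient instrumental variables estimation of nonlinear models,'' \emph{Econometrica}, 58, 809--837.

\bibitem{Nu} Nussbaum, M. (1996): ``Asymptotic equivalence of density estimation and Gaussian white noise,'' \emph{Annals of Statistics}, 24, 2399--2430.

\bibitem{Re} Reiss, M. (2008): ``Asymptotic equivalence for nonparametric regression with multivariate and random design,'' \emph{Annals of Statistics}, 36, 1957--1982.

\bibitem{Ro} Robins, J., L. Li, E. Tchetgen, and A. van der Vaart (2008): ``Higher order influence functions and minimax estimation of nonlinear functionals,'' \emph{IMS Collections}, 2, 335--421.

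\bibitem{Tr} Tropp, J. A. (2012): ``User-friendly tail bounds for sums of random matrices,'' \emph{Foundations of Computational Mathematics}, 12, 389--434.

\end{thebibliography}
\end{document}
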